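# Poisson–Dirichlet cycles for the interchange process and the quantum Heisenberg ferromagnet on hypercubes, Hamming graphs and expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the interchange process weighted by $\theta^{\#\text{cycles}}$, for any real $\theta\ge1$. The case $\theta=2$ represents the quantum Heisenberg ferromagnet. On all Hamming graphs, including the hypercube and the complete graph, and on all expanders of diverging degree, we find the exact threshold for macroscopic cycles and prove that their rescaled lengths converge to the Poisson–Dirichlet law PD($\theta$). This proves a conjecture of Kotecký, Miłoś and Ueltschi and, for $\theta\ge1$, conjectures stated by Adamczak, Kotowski and Miłoś.

## 1. Introduction

Let $G=(V,E)$ be a simple $D$-regular graph with $N$ vertices. Fix $\beta>0$ and $\theta\ge1$. A *link* is a point of $E\times[0,\beta)$. Let $\mathbb P_1$ be the law of a Poisson process $\omega$ of links with intensity $\nu=D^{-1}(\text{counting}\otimes\text{Lebesgue})$.

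Composing the transpositions of the links in time order gives a permutation $\pi$ of $V$. Let $\ell$ be its number of cycles, and let $\ell_1\ge\ell_2\ge\dots$ be their lengths, padded with zeros. The weighted interchange process is
$$\mathbb P(d\omega)=Z^{-1}\theta^{\ell(\omega)}\,\mathbb P_1(d\omega).$$
For $\theta=2$ this is Tóth's representation of the spin-½ Heisenberg ferromagnet [T2]. Goldschmidt, Ueltschi and Windridge [GUW] predicted that macroscopic cycles in such models have Poisson–Dirichlet statistics.

### Previous results

All parameters below are converted to our normalisation.

* **Complete graph.** For $\theta=1$ and $\beta>1$, Schramm [S] proved convergence to PD(1); see [BKLM] for an unweighted variant with reversals. The free energy and critical point are known for $\theta=2$ [T1, Pe, AK] and for all integers $\theta$ [Bj2]. For real $\theta>1$, Björnberg [Bj1] found large cycles when $\beta>\theta$. For integer $\theta$, Björnberg, Fröhlich and Ueltschi [BFU] showed that certain observables have their PD($\theta$) values, but did not obtain the limit law.
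* **The Hamming graph $K_q^2$.** Improving on [MŞ], Adamczak, Kotowski and Miłoś [AKM] proved that macroscopic cycles exist for $\beta>\theta$ and do not exist for $\beta<1/\theta$. They conjectured the PD($\theta$) limit. They also listed as open the critical value, both on $K_q^2$ and for general $\theta$ on the complete graph, and the extension to the hypercube.
* **The hypercube $\{0,1\}^d$, with $\theta=1$.** Kotecký, Miłoś and Ueltschi [KMU] found cycles of length $N^{a}$, with $a=a(\beta)<1/2$, for $\beta>1$ in a time-averaged sense. They conjectured that cycles of order $N$ exist and are Poisson–Dirichlet. Hermon and Salez [HS] obtained macroscopic cycles at $\beta=O(d)$ and asked whether bounded $\beta$ suffices.

In bounded degree, long cycles are known to exist at sufficiently large parameters on sparse random graphs [Po, Kl] and, for $\theta=1$, on $\mathbb Z^d$ with $d\ge5$ [ES].

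### New results

Define
$$\Phi(t)=\int_0^t\Big(\beta u-\log\frac{1+(\theta-1)u}{1-u}\Big)du,\qquad 
\beta_c=\begin{cases}\theta,&1\le\theta\le2,\\[2pt] 2\frac{\theta-1}{\theta-2}\log(\theta-1),&\theta>2.\end{cases}$$
**Throughout, we assume $\beta\ne\beta_c$ if $\theta>2$.** Then $\Phi$ has a unique maximiser $z$ on $[0,1]$, and $z>0$ if and only if $\beta>\beta_c$ (see §2). These are the order parameter and critical point of the mean-field random-cluster model [BGJ].

**Theorem 1.** Let $G$ run through one of the following sequences, where powers are Cartesian:

1. regular graphs with $D\to\infty$ whose transition matrix has second largest eigenvalue bounded away from 1;
2. Hamming graphs $K_q^d$, with $q^d\to\infty$ in any manner;
3. powers $H^d$ of a fixed connected regular graph with at least two vertices, with $d\to\infty$.

Then
$$(\ell_1/N,\ \ell_2/N,\dots)\ \Longrightarrow\ z\cdot \mathrm{PD}(\theta).$$

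Let $P$ be the transition matrix of simple random walk on $G$. Write $\langle f,g\rangle=N^{-1}\sum_xf(x)g(x)$, normalise $\|\cdot\|_1$ and $\|\cdot\|_2$ accordingly, and call $\mathsf m(A)=|A|/N$ the density of $A$. Let $\mathcal L_L$ be the union of the cycles longer than $L$.

**Theorem 2.** Along every sequence of regular graphs with $D\to\infty$,
$$\frac{\log Z}N\to\log\theta+\frac{\theta-1}{\theta}\Big(\Phi(z)-\frac\beta2\Big),\qquad 
\lim_{L\to\infty}\limsup_{N\to\infty}\mathbb E\|P1_{\mathcal L_L}-z\|_1=0 .$$

Since $\langle P1_A,1\rangle=\mathsf m(A)$, long cycles have density $z$. In the setting of Theorem 1, all of this mass lies in macroscopic cycles.

**Corollary 3.** On the graphs of Theorem 1, the Gibbs state of the spin-½ Hamiltonian $-\frac2D\sum_{xy\in E}\vec S_x\cdot\vec S_y$ satisfies
$$\Big\langle \exp\Big(\frac hN\sum_xS^{(3)}_x\Big)\Big\rangle_\beta\to\frac{\sinh(hz/2)}{hz/2},$$
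where $z$ is the largest solution of $z=\tanh(\beta z/2)$ and the limit is read as 1 if $hz=0$. Thus there is long-range order exactly when $\beta>2$.

We do not treat $\theta<1$, the first-order point $\beta=\beta_c$ for $\theta>2$, or graphs of bounded degree.

### Method

We adapt the strategy of Kirkpatrick and Meckes [KM] for the classical mean-field Heisenberg model. They fix the size of the order parameter by an entropy variational principle. They then identify the limit law of a symmetry-invariant statistic through a Stein identity, obtained from a single Gibbs update that barely moves the mean field.

Here the statistic is the cycle partition, the update inserts links, and the limiting Stein operator is the split–merge generator. The main new step, in §6, shows that long cycles are equidistributed in $G$. It uses an update that inserts an entire path of links, which overcomes the vanishing spectral gap of the hypercube.

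## 2. Preliminaries

Constants $c,C>0$ do not depend on $N$, and "whp" means with probability tending to 1. We use the Mecke formula and the Harris and Poincaré inequalities for Poisson processes [LP].

**The maximiser.** Let $b(u)=\log\frac{1+(\theta-1)u}{1-u}$, so that $b'(u)=\theta/[(1+(\theta-1)u)(1-u)]$. For $\theta\le2$, $b$ is strictly convex and $b'(0)=\theta$, which gives the claims about $z$.

For $\theta>2$, $b'$ is symmetric about $u_0=\frac{\theta-2}{2(\theta-1)}$, decreasing before $u_0$ and increasing after it. So $\Phi$ has at most one positive local maximum. At $\beta_c=b(2u_0)/(2u_0)$, the function $\Phi'$ is odd about $u_0$, and the maximisers are $0$ and $2u_0$. The claims follow because $\Phi(t)$ is strictly increasing in $\beta$ for $t>0$.

**Inserting a link.** Adding a link multiplies $\pi$ by a transposition, and so changes $\ell$ by $\pm1$. The Mecke formula gives, for $h\ge0$,
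$$\mathbb E\sum_{u\in\omega}h(u,\omega)\le\theta\int\mathbb E\,h(u,\omega+u)\,\nu(du).\tag{1}$$
The density of $\mathbb P$ with respect to the Poisson process of intensity $\theta\nu$ is proportional to the decreasing function $\theta^{\ell-|\omega|}$. By Harris' inequality, that Poisson process stochastically dominates $\omega$.

**Concentration.** We use the following case of [Wu, Proposition 3.1]. Suppose $\Psi$ is a function of a Poisson process of total intensity at most $C_1n$, and adding a point changes $\Psi$ by at most $C_2$. Then
$$\Pr(|\Psi-\mathbb E\Psi|\ge\delta n)\le2e^{-cn},\qquad c=c(C_1,C_2,\delta)>0.\tag{2}$$

**Nets.** For $0<\delta\le1$, let $R_\delta$ be the number of eigenvalues of $P$ of modulus greater than $\delta$. Since $\operatorname{Tr}P^2=N/D$, we have $R_\delta\le N/(D\delta^2)$. There is a set $\mathcal N_\delta\subset[-1,1]^V$ such that
$$|\mathcal N_\delta|\le(3/\delta)^{R_\delta},\qquad \min_{g\in\mathcal N_\delta}\|P\zeta-g\|_2\le2\delta\quad\text{for all }\zeta\in[-1,1]^V.\tag{3}$$
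To construct it, take a $\delta$-net of the unit ball in the span of the corresponding eigenvectors and truncate its elements to $[-1,1]$.

**Cyclic distance.** Let $d_\pi(x,y)=\min\{|i|:\pi^ix=y\}$, which is infinite if $x$ and $y$ lie in different cycles.

## 3. Proof of Theorem 2

Fix $L$. View the links as a multigraph on $V$, and let $T$ be the union of its components that are trees with at most $L$ vertices. Every tree component is a single cycle of $\pi$. Write $\operatorname{comp}(S)$ for the number of components in a union of components $S$.

**Lemma 4.** We have $\mathbb E\,\mathsf m(V\setminus(T\cup\mathcal L_L))=o(1)$ and $\mathbb E[\ell-\operatorname{comp}(T)]\le N/L+o(N)$.

*Proof.* Add the links in time order. Call a link bad if its endpoints are at cyclic distance at most $L$ in the permutation formed by the earlier links. By (1), the expected number of bad links is at most $\theta\beta NL/D$.

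Count the cycles of length at most $L$ that are not tree components. A merge cannot increase this count, because merging two tree components gives a tree component. A split increases it by at most 2, and only if the link is bad. The expected final count is therefore $o(N)$. Finally, at most $N/L$ cycles are longer than $L$. ∎

For the second assertion of Theorem 2, it thus suffices to show that $\mathbb E\|P1_T-(1-z)\|_1\to0$ as $N\to\infty$ and then $L\to\infty$.

**The case $\theta=1$.** Here $Z=1$. An exploration of at most $L+1$ vertices of a component agrees with a Poisson($\beta$) branching process with probability $1-O(1/D)$. So, uniformly in $x$, $\mathbb P(x\in T)$ converges to the probability that the total progeny is at most $L$. This tends to $1-z$ as $L\to\infty$.

Fix $x$. For $v\in T$, let $a_v$ be the $P(x,\cdot)$-mass of the component of $v$, and put $a_v=0$ otherwise. Adding a link on $vw$ changes $P1_T(x)$ by at most $a_v+a_w$. The Poincaré inequality gives
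$$\operatorname{Var}P1_T(x)\le2\beta\,\mathbb E\sum_va_v^2\le2\beta L^2/D,$$
which completes this case.

**The case $\theta>1$.** We compare with a two-colour model, as in [BGJ, BBC], and use nets as in [BM]. Put $a=1-1/\theta$. For $S\subset V$, let $e(S)$ be the number of links inside $S$, and set
$$w(S)=\mathbb E_1\big[(\theta-1)^{|S|-e(S)}\,1\{\text{no link joins }S\text{ to }S^c\}\big].$$
Let $Q_S$ be the probability measure obtained by normalising this integrand. It is a Poisson process with intensity $\nu/(\theta-1)$ inside $S$, intensity $\nu$ inside $S^c$, and no links between them. Direct calculation gives
$$N^{-1}\log w(S)=\mathsf m(S)\big(\log(\theta-1)-\beta\big)+\frac\beta{2a}\langle1_S,P1_S\rangle .$$
Let $\mathsf h$ be the binary entropy function. For $0\le r\le a$, define
$$\phi(r)=\mathsf h(r)+r\big(\log(\theta-1)-\beta\big)+\frac{\beta r^2}{2a}.$$
Differentiating shows that $\phi(a(1-t))=\log\theta+a(\Phi(t)-\beta/2)$. So the unique maximiser of $\phi$ on $[0,a]$ is $r_*=a(1-z)$.

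*Lower bound.* Since $\ell\ge\operatorname{comp}(V)$, expanding $\theta=1+(\theta-1)$ on each component gives
$$Z\ge\sum_Sw(S)\,Q_S\big[(\theta-1)^{\operatorname{cyc}(S)}\big],\qquad \operatorname{cyc}(S)=e(S)-|S|+\operatorname{comp}(S).$$
Put each vertex in $S$ independently with probability $r_*$, and then sample the links from $Q_S$. By Jensen's inequality, with expectation taken in this experiment,
$$\log Z\ge N\phi(r_*)-|\log(\theta-1)|\,\mathrm E\operatorname{cyc}(S).$$

The component of a vertex of $S$ is dominated by a Poisson branching process of mean $\beta r_*/(\theta-1)=\beta(1-z)/\theta$. This mean is at most 1. Indeed, if $z=0$ then $\beta-\theta=\Phi''(0)\le0$, and if $z>0$ then $\beta z=\log(1+\frac{\theta z}{1-z})\le\frac{\theta z}{1-z}$. So the total progeny $\Xi$ is almost surely finite.

The cycle rank $\operatorname{cyc}(S)$ is at most the number of links in $S$ whose endpoints stay connected when the link is removed. By the Mecke formula, its mean is at most $CN\,\mathrm E\min(1,\Xi/D)=o(N)$. Hence
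$$N^{-1}\log Z\ge\phi(r_*)-o(1).\tag{4}$$

*Upper bound.* Now sample $\omega$ from $\mathbb P$, and put each component of $T$ in $S$ independently with probability $a$. Let $p$ be the law of $S$. Given $S$, the density of $\omega$ with respect to $Q_S$ equals
$$\frac{w(S)\,\theta^{\ell-\operatorname{comp}(T)}}{Z\,p(S)}$$
on its support. Relative entropy is nonnegative, so Lemma 4 gives
$$\log Z\le\operatorname{Ent}(p)+\mathbb E\log w(S)+(N/L)\log\theta+o(N),\tag{5}$$
where Ent is Shannon entropy.

By conditional independence of the components, $\mathbb E\|P1_S-aP1_T\|_2^2\le L/D$. Take $\delta=D^{-1/4}$, so that $\log|\mathcal N_\delta|=o(N)$. Choose $g\in\mathcal N_\delta$, as a function of $\omega$ alone, within $2\delta$ of $aP1_T$.

Let $r=\mathbb E[1_S\mid g]$. Since $g$ depends only on $\omega$, we have $r\in[0,a]^V$. Also $\mathbb E\|P1_S-g\|_2=o(1)$, and hence $\mathbb E\|Pr-g\|_2=o(1)$ by Jensen's inequality. Therefore
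$$\mathbb E\langle1_S,P1_S\rangle=\mathbb E\langle r,g\rangle+o(1)=\mathbb E\langle r,Pr\rangle+o(1)\le\mathbb E\|r\|_2^2+o(1).$$
Subadditivity of entropy gives $\operatorname{Ent}(p)\le\log|\mathcal N_\delta|+\mathbb E\sum_x\mathsf h(r_x)$. So (5) becomes
$$N^{-1}\log Z\le \mathbb E\,N^{-1}\sum_x\phi(r_x)+L^{-1}\log\theta+o(1).$$

Together with (4), this proves the free energy formula. It also forces $\mathbb E\|r-r_*\|_1\to0$ as $N\to\infty$ and then $L\to\infty$, because $r_*$ is the unique maximiser. Since $\mathbb E\|aP1_T-Pr\|_2=o(1)$, Theorem 2 follows. ∎

If $z=0$, Theorem 1 follows from $\ell_1/N\le L/N+\mathsf m(\mathcal L_L)$. **From now on we assume $z>0$.**

## 4. A Stein identity

Make time periodic. Following a particle forward in time and across every link it meets traces a loop in $V\times[0,\beta)$. Loops correspond to cycles of $\pi$.

Colour each loop red with probability $1/\theta$ and blue otherwise, independently. Let $\tau_{xy}$ be the transposition of $x$ and $y$. For a function $\Psi$ of the lengths of the red cycles, define
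$$\mathcal D\Psi=\frac1N\sum_{x,y\text{ red}}P(x,y)\big[\Psi(\pi\tau_{xy})-\Psi(\pi)\big],$$
where vertices keep their colours.

**Lemma 5.** There is $C=C(\beta)$ such that:

(i) $|\mathbb E\mathcal D\Psi|\le C\|\Psi\|_\infty N^{-1/2}$;

(ii) if $\Psi$ counts the red cycles with length in $(L,K]$, then $|\mathbb E\mathcal D\Psi|\le CL^{-1/2}$.

*Proof.* We first recall Björnberg's colouring lemma [Bj1]. A coloured configuration has weight $(\theta-1)^{\#\text{blue loops}}$ relative to $\mathbb P_1$. Fix the set of vertices that are blue at time 0, and reveal the trajectories of the particles starting there. The weight, and the requirement that this set be $\pi$-invariant, depend only on these trajectories. Hence, given the blue loops, the links with both ends red form a Poisson process $\eta$ of intensity $\nu$ on
$$\mathbb X=\{(xy,t):(x,t)\text{ and }(y,t)\text{ are red}\}.$$
Write $\mathbb E'$ for this conditional expectation. For every bounded function $\psi$ of $\eta$, the Mecke formula gives
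$$\int_{\mathbb X}\mathbb E'[\psi(\eta+u)-\psi(\eta)]\,\nu(du)=\mathbb E'\big[\psi(\eta)\,(|\eta|-\nu(\mathbb X))\big].\tag{6}$$

Adding $(xy,t)$ multiplies the return permutation of the slice at time $t$ by $\tau_{xy}$. The coloured model is invariant under rotation of time. So for $\psi=\Psi$, the left side of (6) has expectation $\frac{\beta N}2\mathbb E\mathcal D\Psi$. The right side has modulus at most $\|\Psi\|_\infty\sqrt{\beta N/2}$. This proves (i).

For (ii) we use a fluctuation argument in the spirit of [AKN]. Suppose $\psi$ is determined by following the loop from a red point $(x,0)$ for $n$ turns. While at $(v,t)$, examine the points $(e,t)\in\mathbb X$ with $v\in e$ that have not been examined before. The examined set has $\nu$-measure at most $\beta n$. The number of distinct links found, minus the measure examined, is a martingale with variance at most $\beta n$. Given the exploration, the rest of $\eta$ is still Poisson and contributes zero to the right side of (6). So that side has modulus at most $\|\psi\|_\infty\sqrt{\beta n}$.

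Let $C_x$ be the cycle of $x$. Then $\Psi$ is the sum, over red $x$ and $i\ge0$, of
$$|C_x|^{-1}\,1\{2^iL<|C_x|\le\min(2^{i+1}L,K)\}.$$
The bounds for these terms sum to at most $N\sum_i(2^iL)^{-1}\sqrt{\beta2^{i+1}L}\le CN/\sqrt L$. ∎

Define the density of *self-contacts* at range $K$ by
$$s_K=\frac1N\sum_{x,y}P(x,y)\,1\{d_\pi(x,y)\le K\}.$$
The next lemma is a fixed-time version of Berestycki's balance between splits and merges [Be]. It says that if self-contacts at range $K$ are rare, then little mass lies in long cycles of length at most $K$.

**Lemma 6.** If $K=K_N\to\infty$, then
$$\limsup_N\mathbb E\|P1_{\mathcal L_K}-z\|_1\le\frac{3\theta^2}{z}\limsup_N\mathbb Es_K .$$

*Proof.* Fix $L$, let $\mathcal M=\mathcal L_L\setminus\mathcal L_K$, and take $\Psi$ as in Lemma 5(ii). A transposition of red vertices $x,y$ acts as follows.

* If $x\in\mathcal M$ and $y\in\mathcal L_L$ lie in different cycles, it decreases $\Psi$ by at least 1. Such a pair is red with probability $\theta^{-2}$.
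* A split increases $\Psi$ by at most 2, and only if $d_\pi(x,y)\le K$.
* A merge increases $\Psi$ by at most 1, and only if $x$ or $y$ lies in $\mathcal L_{L/2}\setminus\mathcal L_L$.

Pairs in the same cycle of $\mathcal M$ are counted in $s_K$. So Lemma 5(ii) gives
$$\theta^{-2}\,\mathbb E\big[\langle1_{\mathcal M},P1_{\mathcal L_L}\rangle-s_K\big]\le2\mathbb Es_K+2\mathbb E\,\mathsf m(\mathcal L_{L/2}\setminus\mathcal L_L)+CL^{-1/2}.$$
By Theorem 2,
$$z\limsup_N\mathbb E\,\mathsf m(\mathcal M)\le3\theta^2\limsup_N\mathbb Es_K+o_{L\to\infty}(1).$$
Now use $\|P1_{\mathcal L_K}-z\|_1\le\mathsf m(\mathcal M)+\|P1_{\mathcal L_L}-z\|_1$ and let $L\to\infty$. ∎

We will bound $s_K$ by cutting cycles into arcs. Leave cycles of length at most $4K$ whole. Cut each longer cycle into arcs of between $2K$ and $4K$ vertices, and rotate the cuts uniformly at random. Two vertices at cyclic distance at most $K$ lie in the same block with probability at least ½. Hence some such partition $\mathcal B$ satisfies
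$$s_K\le2\sum_{B\in\mathcal B}\langle1_B,P1_B\rangle.\tag{7}$$

## 5. The geometric input

Fix parameters $k$ and $\Lambda$. A *flow from $A$ to $B$ in $I$* assigns weights $\Gamma(\gamma)\ge0$ to self-avoiding paths $\gamma=(v_1,\dots,v_j)$ in $I$ with $v_1\in A$, $v_j\in B$ and $1\le j\le k$. We require that:

* $\Gamma(\gamma)\le\Lambda D^{1-j}$;
* the paths starting at any given vertex have total weight at most 1, and so do the paths ending there.

The *mass* of a flow is its total weight. Let $I_0$ be the set of vertices touched by no link of a Poisson process of intensity $\theta\nu$.

Every sequence of Hamming graphs as in Theorem 1 has a subsequence on which $d\to\infty$ or $d$ is constant. In the latter case the spectral gap is at least $1/d$. It therefore suffices to treat two cases:

* **(E)** the expanders of item 1;
* **(P)** $G=H^d$ with $d\to\infty$, where $H$ is either fixed or a complete graph of varying size.

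**Lemma 7.** In both cases there are integers $k,M\to\infty$ and numbers $\Lambda\ge1$, with $\Lambda k^k=M^{o(1)}$, such that the following hold for each fixed $\delta\in(0,1]$.

(a) $MR_\delta=o(N)$.

(b) There is $c(\delta)>0$ with this property. For any deterministic family of $e^{o(N)}$ sets of density at least $\delta$, whp every pair $A,B$ in the family admits a flow from $A$ to $B$ in $I_0$ of mass at least $c(\delta)N$.

*Proof in case (E).* Take $M=\lfloor\sqrt D\rfloor$, $k=\lceil\log\log D\rceil$ and $\Lambda=1$. Part (a) follows from $R_\delta\le N/(D\delta^2)$.

By the spectral gap, there is a constant $t$, depending only on $\delta$ and the gap, with $\langle1_A,(\frac{1+P}2)^t1_B\rangle\ge\delta^2/2$. So $\langle1_A,P^i1_B\rangle\ge\delta^2/2$ for some $i\le t$. Give weight $D^{-i}$ to each self-avoiding $i$-step path from $A$ to $B$ in $I_0$. This is a flow.

The self-intersecting walks have total weight at most $Nt^2/D$. Each path lies in $I_0$ with probability at least $e^{-\theta\beta(t+1)}$. So the expected mass is at least $cN$. Adding one link changes the mass by at most $2(t+1)$, and (2) with a union bound proves (b).

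*Proof in case (P).* Let $q=|V(H)|$, so that $d\le D\le dq$. Take
$$k_0=\lceil d^{2/3}\rceil,\qquad k=5k_0+1,\qquad\Lambda=D^k,\qquad M=\lceil D^{d^{3/4}}\rceil .$$
Then $\Lambda k^k=M^{o(1)}$ and $M=N^{o(1)}$.

A uniformly chosen eigenvalue of $P$ is the average of $d$ independent uniformly chosen eigenvalues of the walk on $H$. These are centred and lie in $[-1,1]$, so Hoeffding's inequality gives $R_\delta/N\le2e^{-\delta^2d/2}$. If $H=K_q$ with $q\ge4^{1/\delta}$, the eigenvalues for $H$ are $1$ and $-1/(q-1)\ge-\delta$. An average of modulus greater than $\delta$ then requires at least $\delta d$ ones, so $R_\delta/N\le2^dq^{-\delta d}\le N^{-\delta/2}$. In all cases $R_\delta\le2N^{1-c}$, which proves (a).

For (b), let $u,v$ be at graph distance at most 3, allowing $u=v$, and fix a geodesic between them. Move one coordinate that the geodesic does not use to a neighbouring value. This gives at least $D/2$ disjoint translates of the geodesic, each joining a neighbour of $u$ to a neighbour of $v$. Each lies in $I_0$ with probability at least $e^{-4\theta\beta}$. By (2), the probability that none does is at most $2e^{-cD}$.

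Call $w$ *good* if some translate lies in $I_0$ for every such pair with $\operatorname{dist}(u,w)\le k_0+1$. Since $(D+1)^{k_0+4}e^{-cD}\to0$, whp all but $o(N)$ vertices are good.

A good vertex $w\in I_0$ is joined to any $w'\in I_0$ within distance $k_0$ by a path in $I_0$ with at most $k$ vertices. To see this, take a geodesic from $w$ to $w'$ and replace each interior vertex by a neighbour in $I_0$, using the case $u=v$. Consecutive vertices are now within distance 3. Join them through translates, using at most 5 steps each time, and erase loops.

By (2), whp every set $A$ in the family has $\mathsf m(A\cap I_0)\ge3c$, where $c=\delta e^{-\theta\beta}/4$. By the bounded differences inequality, any two sets of density at least $c$ are within distance $O(\sqrt d)\le k_0$. We can therefore greedily match at least $cN$ distinct good vertices of $A\cap I_0$ to distinct vertices of $B\cap I_0$, each within distance $k_0$. Give weight 1 to one connecting path for each matched pair. Since $\Lambda=D^k$, this is a flow. ∎

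From now on, $\mathcal L=\mathcal L_M$. Note that (a) implies $M=o(N)$.

**Lemma 8.** We have $\mathbb Es_M\to0$ and $\mathbb E\|P1_{\mathcal L}-z\|_1\to0$.

*Proof.* Let $\Pi$ be the spectral projection of $P$ onto the eigenvalues of modulus greater than $\delta$. Then $P\le\delta+\Pi$ as quadratic forms. The indicators of the blocks in (7) are orthogonal, so $\sum_B\|\Pi1_B\|_2^2/\mathsf m(B)\le R_\delta$. Taking $K=M$ in (7) gives $s_M\le2\delta+8MR_\delta/N$. Apply Lemma 7(a), let $\delta\to0$, and then apply Lemma 6. ∎

## 6. Long cycles are equidistributed

Define the future and past averages
$$U_mf=\frac1m\sum_{i=1}^mf\circ\pi^i,\qquad U_m^*f=\frac1m\sum_{i=1}^mf\circ\pi^{-i},$$
and let $\mathcal V(F)=\min_{c\in\mathbb R}\|1_{\mathcal L}(F-c)\|_2^2$.

**Proposition 9.** For each fixed $\delta$, we have $\max_{f\in\mathcal N_\delta}\mathcal V(U_Mf)\to0$ in probability.

The idea is related to the indistinguishability argument of Lyons and Schramm [LS]. If two parts of the long cycles had different averages, we could splice the past of one to the future of the other. But at a suitable scale, past and future averages nearly agree at most points. The work lies in showing that splice points are not exceptional.

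*Proof.* Suppose that, along a subsequence, the maximum exceeds $2\eta$ with probability at least $\eta$, for some $\eta\in(0,1)$. Put $\alpha=\eta/50$.

**Step 1: the update.** Let $\varepsilon=k^{-2}$, and call $[\beta-\varepsilon,\beta)$ the *window*. Let $I$ be the set of vertices touched by no link before the window. By stochastic domination, $I$ can be coupled to contain $I_0$.

A *route* is a walk $\rho=(x,v_1,\dots,v_j,y)$ in which $(v_1,\dots,v_j)$ is a self-avoiding path in $I$ and $1\le j\le k$. A route whose vertices are all distinct is called

* *vacant* if no window link touches it;
* *present* if the window links touching it consist of exactly one link on each of its $j+1$ edges, at times increasing from $x$ to $y$.

A present route is a component of the multigraph of window links, oriented by time. So distinct present routes are vertex-disjoint.

To *fill* a vacant route is to add links that make it present. Write $\omega^\rho$ for the result. Filling does not change $I$. Before filling, the $v_i$ are fixed points of $\pi$. The new permutation $\pi'$ agrees with $\pi$, except that
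$$\pi^{-1}x\mapsto y,\qquad \pi^{-1}y\mapsto v_j\mapsto\dots\mapsto v_1\mapsto x.\tag{8}$$
In particular, $\ell$ changes by $-j\pm1$.

A *move* is the addition of one link or the filling of one vacant route. A move changes the orbit segment $(\pi^iv)_{|i|\le M}$ for only $O(M+k)=O(M)$ vertices $v$.

**Step 2: a stable choice of test function.** An exact maximiser might change after a move. We therefore use the exponential mechanism of McSherry and Talwar [MT].

Consider a set of $e^{o(N/M)}$ objects, each with a score that a move changes by $O(M/N)$. Given $\omega$, select an object with probability proportional to $\exp(\frac NM\,\text{score})$. Then whp its score is within $o(1)$ of the maximum. Moreover, a move changes every selection probability by a factor bounded above and below.

Select $f\in\mathcal N_\delta$ in this way, with score $\mathcal V(U_Mf)$. The requirements hold by (3), Lemma 7(a) and Step 1.

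Next we choose a scale. Let $m_i=\lceil\log M\rceil^i$. For every $\pi$ and every $|f|\le1$,
$$\sum_i\Big(\|U_{m_i}f-U_{m_{i+1}}f\|_2^2+\|U^*_{m_i}f-U_{m_{i+1}}f\|_2^2\Big)\le C.$$
Indeed, diagonalise the unitary map $f\mapsto f\circ\pi$. At an eigenvalue with principal argument $t\neq0$, both differences have multipliers bounded by $C\min\{1,\ m_{i+1}|t|,\ (m_i|t|)^{-1}\}$. The squares of these bounds have a uniformly bounded sum. At $t=0$ the multipliers vanish.

The number of indices $i$ with $M^{1/3}\le m_i<m_{i+1}\le M^{2/3}$ tends to infinity. So there are deterministic $m=m_i$ and $m'=m_{i+1}$ in this range such that $F=U_{m'}f$ satisfies
$$\mathbb E\|U_mf-F\|_2^2+\mathbb E\|U_m^*f-F\|_2^2\to0.\tag{9}$$

**Step 3: two sets with different averages.** We have $\|U_MF-U_Mf\|_\infty\le2m'/M$, and $U_M$ is a contraction on $L^2(\mathcal L)$ that preserves constants. Hence $\mathcal V(F)\ge\mathcal V(U_Mf)-o(1)$. So $\mathcal V(F)\ge\eta$ with probability at least $\eta/2$.

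On this event, define $b_-$ and $b_+$ by
$$b_-=\min\{b:\mathsf m(\mathcal L\cap\{F\le b\})\ge3\alpha\},\qquad b_+=\max\{b:\mathsf m(\mathcal L\cap\{F\ge b\})\ge3\alpha\}.$$
Then $b_+-b_-\ge5\alpha$, since otherwise $\mathcal V(F)\le25\alpha^2+24\alpha<\eta$. By the pigeonhole principle, there is a deterministic $b\in\alpha\mathbb Z$ such that $b_-\le b$ and $b+4\alpha\le b_+$ with probability at least $c$. Set
$$X=\{x\in\mathcal L:F(x)\le b,\ U_m^*f(x)\le b+\alpha\},$$
$$Y=\{y\in\mathcal L:F(y)\ge b+4\alpha,\ U_mf(y)\ge b+3\alpha\}.$$
By (9), with probability bounded away from 0, both sets have density at least $2\alpha$.

The function $F$ changes by at most $2/m'$ per step along a cycle, and $m/m'\to0$. So for large $N$,
$$d_\pi(x,y)>m\qquad\text{for all }x\in X,\ y\in Y.\tag{10}$$

**Step 4: many vacant routes from $X$ to $Y$.** Let $c_1=c(\alpha/2)\le1$ be given by Lemma 7(b), and put $\delta'=c_1\alpha^2/20$. Given $\omega$ and $f$, select $(g,g')\in\mathcal N_{\delta'}^2$ by the mechanism of Step 2, with score
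$$-\|g-P1_X\|_1-\|g'-P1_Y\|_1.$$
This is allowed because, for fixed $f$, a move changes $X$ and $Y$ at $O(M)$ vertices. By (3), whp both norms are at most $5\delta'$.

We call $f,g,g'$ the *marks*, and expectations now include them. A move changes the conditional probability of any given marks by a bounded factor.

Let $A=\{g\ge\alpha\}$ and $B=\{g'\ge\alpha\}$. Let $\Gamma$ be a flow of maximal mass from $A$ to $B$ in $I$, chosen as a function of $(I,A,B)$. Give the route $\rho=(x,\gamma,y)$ the weight $\hat\Gamma(\rho)=\Gamma(\gamma)/D^2$. For fixed marks, $\hat\Gamma$ does not depend on the window links. Since $P$ is doubly stochastic, every vertex $v$ satisfies
$$\hat\Gamma(\text{routes starting at }v)\le1,\qquad\hat\Gamma(\text{routes ending at }v)\le1.\tag{11}$$

If $\mathsf m(X)\ge2\alpha$ and $\|g-P1_X\|_1\le5\delta'$, then $\mathsf m(A)\ge\langle g,1\rangle-\alpha\ge\alpha/2$. The same holds for $B$. Both sets belong to a deterministic family of size $e^{o(N)}$. So, with probability bounded away from 0, $\Gamma$ has mass at least $c_1N$ and
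$$\hat\Gamma(x\in X,\ y\in Y)=\sum_\gamma\Gamma(\gamma)\,P1_X(v_1)\,P1_Y(v_j)\ge\sum_\gamma\Gamma(\gamma)g(v_1)g'(v_j)-10\delta'N\ge\frac{c_1\alpha^2N}2.$$

Let $\chi(v)$ be the total weight of the routes containing $v$, so that $\sum_v\chi(v)\le(k+2)N$. The routes touched by window links have total weight at most the sum of $\chi(v)+\chi(w)$ over all window links $(vw,t)$. Inequality (1) remains valid with the marks held fixed, at the cost of a constant factor. So the expectation of this sum is at most $C\varepsilon(k+2)N=o(N)$.

An untouched route from $X$ to $Y$ has distinct vertices, because its interior vertices are fixed points while $x\ne y$ lie in $\mathcal L$. Hence
$$\mathbb E\,\hat\Gamma(\text{vacant routes from }X\text{ to }Y)\ge cN.\tag{12}$$

**Step 5: filling the routes.** Put
$$W_\rho=\hat\Gamma(\rho)\,\theta^j\,(j+1)!\,(D/\varepsilon)^{j+1},\qquad n=\lfloor M^{1/4}\rfloor.$$
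The definition of a flow gives $W_\rho\le\Lambda\theta^k(k+1)!\,k^{2(k+1)}=M^{o(1)}$. So $W_\rho\le n$ for large $N$.

Under $\mathbb P_1$, condition on everything except the window links touching $\rho$. The ratio of the probabilities that $\rho$ is present and that it is vacant is then $(\varepsilon/D)^{j+1}/(j+1)!$. Filling $\rho$ multiplies $\theta^\ell$ by $\theta^{-j\pm1}$, and it changes the probability of the marks by a bounded factor. Consequently,
$$\mathbb E\sum_{\rho\text{ present}}W_\rho\,h(\rho,\omega)\ \asymp\ \mathbb E\sum_{\rho\text{ vacant}}\hat\Gamma(\rho)\,h(\rho,\omega^\rho).\tag{13}$$
This holds for every $h\ge0$ that does not depend on the exact times of the links of $\rho$. The function $h$ may depend on the marks, which are held fixed. **The implied constants do not depend on $k$ or $h$.**

Define $W(y)=W_\rho$ if $y\in\mathcal L_n$ is the last vertex of a present route $\rho$, and $W(y)=0$ otherwise. Let $J=|U_mf-U_m^*f|$.

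Fill a vacant route from $x\in X$ to $y\in Y$. By (8) and (10), and since $x,y\in\mathcal L$, we have $\pi'^{\,i}y=\pi^iy$ and $\pi'^{\,-i}y=\pi^{-i}x$ for $1\le i\le m$. So in the new configuration $y\in\mathcal L_n$ and $J(y)\ge2\alpha$. Now (12) and (13) give
$$\mathbb E\langle W,J\rangle\ge c.\tag{14}$$

**Step 6: present routes do not cluster along cycles.** By (11) and (13), $\mathbb E\sum_{\rho\text{ present}}W_\rho\le CN$. In particular $\mathbb E\|W\|_1\le C$.

Let $O_\rho=\{\pi^iy:1\le i\le n\}$, where $y$ is the last vertex of $\rho$. Since $W$ is supported on $\mathcal L_n$,
$$N\sum_{i=1}^n\langle W,W\circ\pi^i\rangle\le\sum_{\rho'\text{ present}}W_{\rho'}\sum_{\substack{\rho\text{ present}\\\rho\ne\rho'}}W_\rho\,1\{\rho'\text{ ends in }O_\rho\}.$$
Apply (13) to the sum over $\rho'$. Any $\rho\ne\rho'$ that is present in $\omega^{\rho'}$ is also present in $\omega$, and is disjoint from $\rho'$. If $O_\rho(\omega)$ contains neither endpoint of $\rho'$, then by (8) filling $\rho'$ leaves $O_\rho$ unchanged, and the indicator vanishes. By (11), the remaining routes $\rho'$ have total $\hat\Gamma$-weight at most $2n$. Therefore
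$$\mathbb E\sum_{i=1}^n\langle W,W\circ\pi^i\rangle\le Cn.$$
Using also $W\le n$, we obtain
$$\mathbb E\|U_nW\|_2^2\le\frac1n\mathbb E\|W\|_2^2+\frac2n\,\mathbb E\sum_{i=1}^n\langle W,W\circ\pi^i\rangle\le C.$$

Finally, $J$ changes by at most $4/m$ per step along a cycle, so $\|J-U_n^*J\|_\infty\le4n/m\to0$. By Cauchy–Schwarz and (9),
$$\mathbb E\langle W,J\rangle\le\mathbb E\langle U_nW,J\rangle+o(1)\le C\big(\mathbb E\|J\|_2^2\big)^{1/2}+o(1)\to0.$$
This contradicts (14). ∎

**Corollary 10.** There is a random variable $\Delta\ge0$ with $\mathbb E\Delta\to0$ such that, for all $\xi,\zeta\in[-1,1]^V$ with $\xi$ supported on $\mathcal L$,
$$\big|\langle\xi,P\zeta\rangle-\langle\xi,1\rangle\langle\zeta,1\rangle\big|\le\Delta+\|\xi-U_M^*\xi\|_1.\tag{15}$$

*Proof.* Apply Proposition 9 and (3), and let $\delta\to0$. This gives numbers $c_\zeta\in[-1,1]$ with $\sup_\zeta\|1_{\mathcal L}(U_MP\zeta-c_\zeta)\|_1\to0$ in probability.

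Summing over the invariant set $\mathcal L$ gives $\langle P1_{\mathcal L},\zeta\rangle-c_\zeta\,\mathsf m(\mathcal L)\to0$ in probability, uniformly in $\zeta$. By Lemma 8 and $z>0$, we may therefore replace $c_\zeta$ by $\langle\zeta,1\rangle$.

Take $\Delta=\sup_\zeta\|1_{\mathcal L}(U_MP\zeta-\langle\zeta,1\rangle)\|_1\le2$. Then (15) follows from $\langle U_M^*\xi,P\zeta\rangle=\langle\xi,U_MP\zeta\rangle$. ∎

## 7. Proof of Theorem 1

Let $\nabla=\{x_1\ge x_2\ge\dots\ge0:\sum x_i\le1\}$, with the supremum metric. This space is compact. Let $x$ be a subsequential limit in law of $(\ell_i/N)_i$. We show that $x/z$ has law PD($\theta$).

**The total mass is $z$.** Fix $\kappa>0$, and take the partition in (7) with $K=\lfloor\kappa N\rfloor$. The blocks outside $\mathcal L$ contribute at most $s_M$ to the sum.

Give the blocks inside $\mathcal L$ independent fair signs, and let $\xi=\sum\pm1_B$. There are at most $N/(2K)$ cuts, so $\|\xi-U_M^*\xi\|_1\le M/K$. Apply (15) with $\zeta=\xi$ and average over the signs:
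$$\sum_{B\subset\mathcal L}\langle1_B,P1_B\rangle\le\sum_B\mathsf m(B)^2+\Delta+M/K\le4\kappa+\Delta+o(1).$$
Thus $\limsup\mathbb Es_K\le8\kappa$. Lemma 6 gives
$$\limsup_N\mathbb E|\mathsf m(\mathcal L_{\kappa N})-z|\le24\theta^2\kappa/z .$$
For all but countably many $\kappa$, this bound passes to the limit variable $\sum_ix_i1\{x_i>\kappa\}$. Letting $\kappa\to0$ shows that $\sum_ix_i=z$ almost surely.

**The red parts satisfy the split–merge Stein equation.** Let $y^N\in\nabla$ list the red cycle lengths divided by $N$. Along our subsequence, $y^N$ converges in law to the sequence $y$ obtained by keeping each $x_i$ independently with probability $1/\theta$.

For a Lipschitz function $\Psi$ on $\nabla$, define
$$\mathcal G\Psi(y)=\sum_{i\ne j}y_iy_j\big[\Psi(\mathsf M_{ij}y)-\Psi(y)\big]+\sum_iy_i^2\int_0^1\big[\Psi(\mathsf S_i^uy)-\Psi(y)\big]du .$$
Here $\mathsf M_{ij}$ merges parts $i$ and $j$, and $\mathsf S_i^u$ splits $y_i$ into $uy_i$ and $(1-u)y_i$. Both are followed by reordering. The terms involving an index larger than $i_0$ contribute $O(1/i_0)$ in total, so $\mathcal G\Psi$ is continuous.

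Cut the red cycles longer than $\kappa N$ into $O(1/\kappa)$ arcs of at most $\kappa N$ vertices. For red $v,w$, consider the increment $\Psi(\pi\tau_{vw})-\Psi(\pi)$. It is $O(\kappa)$ if $v$ or $w$ lies in no arc, and it oscillates by $O(\kappa)$ on each product of two arcs. For any two arcs $B,B'$, (15) gives
$$|\langle1_B,P1_{B'}\rangle-\mathsf m(B)\mathsf m(B')|\le\Delta+2M/N.$$
So replacing $P(v,w)$ by $1/N$ in $\mathcal D\Psi$ causes an error of $O(\kappa)+O(\kappa^{-2})(\Delta+M/N)$. After this replacement, the sum equals $\mathcal G\Psi(y^N)+O(1/N)$.

Apply Lemma 5(i), let $N\to\infty$, and then let $\kappa\to0$. We obtain
$$\mathbb E\,\mathcal G\Psi(y)=0\qquad\text{for every Lipschitz }\Psi.$$

Thus the law of $y$ is invariant under the Markov kernel $1+\mathcal G$. This kernel preserves $\sigma=\sum_iy_i$, so almost every conditional law given $\sigma$ is also invariant. When $\sigma>0$, the kernel performs a uniform split–merge step on $y/\sigma$ with probability $\sigma^2$ and otherwise does nothing.

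Diaconis, Mayer-Wolf, Zeitouni and Zerner [DMZZ] proved that PD(1) is the only invariant law of the uniform split–merge chain on partitions of total mass 1. Hence, given $\sigma>0$, the sequence $y/\sigma$ has law PD(1).

**Removing the colours.** We use the Ewens formula and Kingman's correspondence [Pi, Chapters 2–3]. A random partition $(p_i)$ of total mass 1 has law PD($\theta$) if and only if
$$\mathbb E\sum_{i_1,\dots,i_r\text{ distinct}}\ \prod_{j=1}^rp_{i_j}^{n_j}=\frac{\theta^r\prod_j(n_j-1)!}{\theta(\theta+1)\cdots(\theta+n-1)}\tag{16}$$
for all $n_1,\dots,n_r\ge1$, where $n=\sum n_j$. The left side is the probability that $n$ independent samples from $(p_i)$ induce a given set partition of $\{1,\dots,n\}$ with block sizes $n_j$.

Let $p(n_1,\dots,n_r)$ be this probability for $x/z$. We compute the same moment of $y$ in two ways: by thinning $x$, and by (16) with parameter 1. This gives
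$$\theta^{-r}z^n\,p(n_1,\dots,n_r)=\mathbb E[\sigma^n]\,\frac{\prod_j(n_j-1)!}{n!}.$$
So for fixed $n$, $p(n_1,\dots,n_r)$ is proportional to $\theta^r\prod_j(n_j-1)!$. Since $x/z$ has total mass 1, these probabilities sum to 1 over all set partitions. They therefore equal the right side of (16), and $x/z$ has law PD($\theta$). Every subsequential limit is the same, which proves Theorem 1. ∎

*Proof of Corollary 3.* By Tóth's representation [T2], the quantum expectation equals $\mathbb E\prod_i\cosh(h\ell_i/2N)$ with $\theta=2$. The product is continuous on $\nabla$. So the limit is $\mathbb E\exp(\frac{hz}2\sum_i\pm p_i)$, where $(p_i)$ has law PD(2) and the signs are independent and fair. The parts with a plus sign have total mass Beta(1,1), so $\sum_i\pm p_i$ is uniform on $[-1,1]$. This gives the formula. For $\theta=2$, the equation $\Phi'(z)=0$ reads $z=\tanh(\beta z/2)$. ∎
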